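\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Anc}{\operatorname{Anc}}
\newcommand{\Des}{\operatorname{Des}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Late}{\operatorname{Late}}
\newcommand{\eff}{\operatorname{eff}}
\newcommand{\Ex}{\mathbb{E}}

\title{Directed Shortcuts Below the $n^{1/3}$ Barrier via Stars and Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an $n$-vertex digraph $G$, a \emph{$D$-shortcut} is a set of edges of the transitive closure whose addition to $G$ makes all finite distances at most $D$. Kogan and Parter showed that $\tilde O(n^2/D^3+(n/D)^{3/2})$ edges always suffice. In particular, $O(n)$ edges give diameter $\tilde O(n^{1/3})$. We improve their bound by a polynomial factor for every $D=n^{\beta}$ with $0<\beta<1$.

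Our first result is that every digraph has an $O(n^{1/3-\delta_0})$-shortcut with $o(n)$ edges, where $\delta_0>0$ is a universal constant. Its proof also gives exact hopsets with $O(n)$ edges and hopbound $O(n^{1/2-\delta_0})$ for all unweighted graphs. Such hopsets are known not to exist for weighted graphs.

Our second result is that $n^{\sigma(\beta)+o(1)}$ edges suffice for diameter $n^\beta$, where $\sigma(\beta)=2-2\sqrt{\beta(1-\beta)}$ for $\beta\le1/5$ and $\sigma(\beta)=\frac32(1-\beta)$ for $\beta\ge1/5$. Together with a known lower bound, this shows that the optimal exponent is $2-\Theta(\sqrt\beta)$ as $\beta\to0$. The previous exponent was $2-3\beta$. All our constructions take deterministic polynomial time.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Our Results on Shortcuts}
Let $G=(V,E)$ be a digraph with $n$ vertices and $m$ edges, and let $TC(G)$ be its transitive closure. The \emph{diameter} of $G$ is its largest finite distance. A set $H\subseteq TC(G)$ is a \emph{$D$-shortcut} if $G\cup H$ has diameter at most $D$. Shortcuts, introduced by Thorup~\cite{Tho92}, are the standard tool for reachability computations whose cost grows with the number of hops. Examples are parallel reachability~\cite{Fin18,JLS19} and the multi-source algorithm of Elkin and Trehan~\cite{ET24}, which pays one rectangular matrix product per hop. The sequential multi-source problem has since been solved at essentially the cost of a single product~\cite{KP26} (see also~\cite{SXY26}). The question underlying the whole approach remains open: \emph{how many edges does a $D$-shortcut need?}

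Connecting all reachable pairs in a random sample of vertices gives $\tilde O(n^2/D^2)$ edges~\cite{UY91}. After three decades, Kogan and Parter~\cite{KP22} improved this to
\begin{equation}\label{eq:KP}
\tilde O\big(n^2/D^3+(n/D)^{3/2}\big).
\end{equation}
Thus $O(n)$ edges suffice for diameter $\tilde O(n^{1/3})$. The best lower bound at this size is $\Omega(n^{1/4})$~\cite{BH23,VXX24}, and the gap is regarded as a major open problem~\cite{BDH26}. Bernstein et al.~\cite{BFH26} recently asked whether $n^{1/3}$ can be beaten even if one may add new vertices and use $m^{1+o(1)}$ edges.

We break the $n^{1/3}$ barrier. Specifically, there is a universal constant $\delta>0$ such that for $n^{(1-\delta)/3}\le D\le n$, every digraph has a $D$-shortcut with
\[
O\big((n/D)^{3/2-\delta}\log n\big)
\]
edges (Theorem~\ref{thm:linear}). In particular, \emph{$o(n)$ edges suffice for diameter $O(n^{1/3-\delta_0})$}, where $\delta_0=\delta/3$.

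For smaller diameters we obtain large and explicit improvements. For every fixed $0<\beta<1$, diameter $\lceil n^\beta\rceil$ is achieved with $n^{\sigma(\beta)+o(1)}$ edges (Theorem~\ref{thm:tradeoff}), where
\begin{equation}\label{eq:sigma}
\sigma(\beta)=2-\min_{k\ge2}\Big(\frac{1-\beta}{k}+k\beta\Big)=
\begin{cases}
2-2\sqrt{\beta(1-\beta)} & \text{if }\beta\le1/5,\\
\frac32(1-\beta) & \text{if }\beta\ge1/5.
\end{cases}
\end{equation}
(Here $k$ is real.) For example, diameter $n^{0.1}$ requires at most $n^{1.4+o(1)}$ edges, while~\eqref{eq:KP} gives $\tilde O(n^{1.7})$. See Table~\ref{tab:compare} for more values. The classical lattice construction shows that $\Omega(n^{2-2\sqrt{2\beta}-\beta})$ edges may be necessary for $\beta\le 1/10$ (see Section~\ref{sec:tradeoff}). Hence the optimal exponent is $2-\Theta(\sqrt\beta)$ as $\beta\to0$.

\begin{table}[h]
\centering
\begin{tabular}{l|ccccccc}
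$\beta$ & 0.01 & 0.05 & 0.1 & 0.2 & 0.25 & 0.3 & $1/3$\\ \hline
Exponent in~\cite{KP22} & 1.97 & 1.85 & 1.7 & 1.4 & 1.25 & 1.1 & 1\\
New exponent & 1.802 & 1.565 & 1.4 & 1.2 & 1.125 & 1.05 & $1-2\delta/3$
\end{tabular}
\caption{Upper bounds on the exponent of $n$ in the size of an $n^\beta$-shortcut.}
\label{tab:compare}
\end{table}

The constant $\delta$ comes from a compactness argument. We give no numerical value for it, and we do not close the gap to $n^{1/4}$. Our algorithm runs in polynomial time, but it is slower than computing $TC(G)$, so it does not speed up a single reachability computation.

\subsection{Our Result on Exact Hopsets}
An \emph{exact hopset} with \emph{hopbound} $D$ is a set $H$ of edges $(x,y)$, each weighted by the distance $d_G(x,y)$, such that every reachable pair has a shortest path with at most $D$ edges in $G\cup H$. Sampling gives $O(n)$ edges and hopbound $\tilde O(\sqrt n)$. Bodwin and Hoppenworth~\cite{BH23} proved that this is optimal for weighted graphs, up to logarithmic factors. For unweighted graphs the known lower bounds are weaker~\cite{HXX25}, but as far as we know, no polynomially better upper bound was available. We show that every unweighted graph, directed or undirected, has an exact hopset with $O(n)$ edges and hopbound $O(n^{1/2-\delta_0})$ (Theorem~\ref{thm:hopset}).

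\subsection{Our Techniques}
This section is an informal overview. The algorithm repeatedly adds a \emph{star} that shortens the long shortest paths the most per edge, up to a constant factor. All the work lies in proving that a good star exists.

Given a distribution on paths, we pass to a set of vertices on which the paths are most concentrated, as measured by a suitable score. The resulting system is \emph{stable}: no subset captures much more than its share of the paths. If a constant fraction of this set lies between the endpoints of a typical path, then a random center gives a good star. Otherwise the system is \emph{thin}. We show that a system cannot be both stable and thin.

Stability has two parameters, $b$ and $d$. Cut the system into $1/r$ slabs, so that comparable vertices of one slab have almost the same ancestors and descendants. Step from a random vertex of a path $P$ to a random ancestor in its slab. Stability forces the outcome to be spread over a set of weight $\Omega(r^d)$. On the other hand, the path of a thin system runs along the boundary of the descendant set of this ancestor. We show that this confines the outcome to a \emph{tube} around $P$ of weight $O(r^{1/(1-b)})$. For $d<1/(1-b)$ this is a contradiction, which yields~\eqref{eq:sigma}.

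The $n^{1/3}$ barrier corresponds to $b=1/2$ and $d=2$, where both estimates are of order $r^2$. Here we classify the vertices of the tube by how far they travel before they reach $P$. We prove that every scale of this distance accounts for weight $\Omega(r^2)$. The number of scales is $\Omega(\log(1/r))$, which is too many. By compactness, excluding this borderline case improves the exponent.

\medskip\noindent\textbf{Related Work.}
Greedy construction of shortcuts with a sum-of-distances potential is due to Bals et al.~\cite{BBB25}, who match~\eqref{eq:KP} by a greedy algorithm. Greedy selection of stars goes back to the 2-hop labels of Cohen et al.~\cite{CHKZ03}. Random centers, with progress measured by ancestor and descendant sets, drive the algorithms of~\cite{Fin18,JLS19}. Passing to the neighborhood of a base path is used for reachability preservers in~\cite{BHT23,BL24}. Our strategy of excluding a borderline configuration of tubes is inspired by the work of Katz, {\L}aba and Tao on the Kakeya problem~\cite{KLT00}. Our proofs do not rely on results from these papers.

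\section{Preliminaries}
\textbf{Graph Notation.} We write $x\leadsto y$ if $y$ is reachable from $x$. In particular, $x\leadsto x$. Digraphs may have cycles. Let $\Anc(y)=\{x:x\leadsto y\}$, $\Des(x)=\{y:x\leadsto y\}$ and $[x,y]=\Des(x)\cap\Anc(y)$. A set $T$ is \emph{convex} if $[x,y]\subseteq T$ for all $x,y\in T$.

Given positive vertex weights $\nu$, we write $\nu(S)$ for the total weight of $S$. A set $S$ is \emph{$v$-sparse} if $\nu(S\cap\Anc(y))\le v$ for every $y\in S$. Subsets of $v$-sparse sets are $v$-sparse.

\medskip\noindent\textbf{Chain Notation.} A \emph{chain} is a nonempty sequence $P=(x_1,\dots,x_\ell)$ of distinct vertices with $x_1\leadsto x_2\leadsto\dots\leadsto x_\ell$. Its \emph{interval} is $I(P)=[x_1,x_\ell]$. We also regard $P$ as the uniform distribution on its vertices. Thus $P(Z)=|P\cap Z|/\ell$ is the \emph{mass} of a set $Z$, and $x\sim P$ is a uniformly random vertex of $P$.

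\begin{fact}\label{fact:suffix}
For a chain $P$, a set $Z$ and $\lambda>0$, the vertices $y\in P\cap Z$ with $P(Z\cap\Des(y))<\lambda$ have total mass less than $\lambda$.
\end{fact}
\begin{proof}
The first such vertex on $P$ reaches all of them.
\end{proof}

\section{The Greedy Star Algorithm}

\subsection{The Algorithm}
A \emph{star} is a pair $(z,Y)$ with $z\in V$ and $\emptyset\ne Y\subseteq V$. Its edges are the edges of $TC(G)$ between $z$ and $Y$, so there are at most $2|Y|$ of them. For a chain $P=(x_1,\dots,x_\ell)$ and $1\le j\le\ell-3$, let
\[
P_j^-=\{x_1,\dots,x_j\}\cap\Anc(z),\qquad P_j^+=\{x_{j+3},\dots,x_\ell\}\cap\Des(z).
\]
The \emph{saving} of the star on $P$ is the number of indices $j$ for which $Y$ meets both sets. If the saving is positive, it equals $a'-a-2$, where $x_a$ is the first vertex of $P$ in $Y\cap\Anc(z)$ and $x_{a'}$ is the last one in $Y\cap\Des(z)$. So if $P$ is a path, a detour through $z$ shortens it by at least the saving.

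\begin{definition}
An \emph{$(n,D)$-instance} is an $n$-vertex digraph together with a random chain $P$ that has exactly $D$ vertices. The \emph{efficiency} of a star $(z,Y)$ is its expected saving on $P$ divided by $|Y|$. We denote by $\eff$ the maximum efficiency of a star.
\end{definition}

\begin{algorithm}[h]
\caption{GreedyStars$(G,D)$}\label{alg:greedy}
\begin{algorithmic}[1]
\State $H\gets\emptyset$;
\While{some pair has finite distance greater than $D$ in $G\cup H$}
\State Fix a shortest path in $G\cup H$ for every such pair;
\State Cut each path into disjoint subpaths with $D$ vertices, discarding the remainder;
\State Let $P$ be uniformly distributed on the multiset of all these subpaths;
\State Add to $H$ the edges of a star of efficiency at least $\eff/3$;\label{ln:star}
\EndWhile
\State \textbf{return} $H$;
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:greedy}
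If every $(n,D)$-instance has $\eff\ge D/f$, then Algorithm~\ref{alg:greedy} computes a $D$-shortcut with $O(f\log n)$ edges in deterministic polynomial time.
\end{lemma}
\begin{proof}
Let $\Psi\le n^3$ be the sum of the finite distances in $G\cup H$ that exceed $D$. An iteration has at least $\Psi/(2D)$ subpaths, and savings on disjoint subpaths of one path add up. So the star $(z,Y)$ decreases the integer $\Psi$ by at least $\Psi|Y|/(6f)$. Hence there are at most $n^3$ iterations, and the sizes $|Y|$ in all but the last one sum to $O(f\log n)$. In the last one $|Y|\le3f$, since a saving is at most $D$.

To implement line~\ref{ln:star}, solve the following linear program for every $z\in V$ and $t\in\{1,\dots,n\}$: maximize $\Ex\sum_j\min\{1,y(P_j^-),y(P_j^+)\}$ over $y\in[0,1]^V$ with $y(V)\le t$. Choose $z$ and $t$ for which the optimum $U$ has the largest ratio $U/t$. Then $U/t\ge\eff$. Put each vertex $x$ in $Y$ independently with probability $y(x)$. As $P_j^-$ and $P_j^+$ are disjoint, the expected saving is at least $(1-1/e)^2U>U/3$, while $\Ex|Y|\le t$. The method of conditional expectations now finds a set $Y$ whose average saving exceeds $|Y|\cdot U/(3t)$.
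\end{proof}

\subsection{Reduction to Stable Systems}\label{sec:reduction}
A \emph{system} consists of a digraph, positive vertex weights $\nu$ with $\nu(V)\le1$, and a random chain $P$. We work with infinite sequences of systems and suppress the index of the sequence. A statement holds \emph{eventually} if it holds for all but finitely many members.

\begin{definition}\label{def:stable}
Let $0<b<1$ and $d>0$, and put $q=1+b(d+1)$. A sequence of systems is \emph{$(b,d)$-stable} if there is a constant $K$ such that for all fixed $\lambda,v\in(0,1]$, eventually every $v$-sparse set $S$ satisfies
\begin{equation}\label{eq:stable}
\Pr[P(S)\ge\lambda]\le K\lambda^{-q}v^b\,\nu(S).
\end{equation}
The sequence is \emph{thin} if $\Ex\,\nu(I(P))\to0$. The pair $(b,d)$ is \emph{admissible} if no $(b,d)$-stable sequence is thin.
\end{definition}
Since every set is $1$-sparse, \eqref{eq:stable} extends to $v>1$.

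We now show how admissible pairs yield efficient stars. Consider an $(n,D)$-instance, and give each vertex the weight
\[
\mu(x)=1+(n/D)\Pr[x\in P].
\]
Then $\mu(V)=2n$. Fix a \emph{threshold} $g_0\in[1,D]$ and a \emph{cost function} $F$. By this we mean a continuous positive function $F(v,g)$, defined for $v>0$ and $g\ge g_0$, with $F(v,g)\ge v/g$ whenever $v\ge g$. A \emph{triple} $(S,v,g)$ consists of reals $g_0\le g\le v\le2n$ and a nonempty set $S$ that is $v$-sparse with respect to $\mu$. Its \emph{score} is
\[
\frac{g\,v\,\Pr[|P\cap S|\ge g]}{\mu(S)\,F(v,g)}.
\]
For each $S$ the score is upper semicontinuous on a compact set of pairs $(v,g)$. So there is an \emph{optimal} triple, of maximum score $\rho$. The triple $(V,2n,D)$ shows that
\begin{equation}\label{eq:rho}
\rho\ge D/F(2n,D).
\end{equation}

\begin{lemma}\label{lem:extremal}
Let $(b,d)$ be admissible and $q=1+b(d+1)$. Consider a sequence of instances, each with its own $g_0$, $F$ and optimal triple $(S,v,g)$. Suppose that $g/g_0\to\infty$, and that for all fixed $\tau,\lambda\in(0,1]$,
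\begin{equation}\label{eq:local}
F(\tau v,\lambda g)/F(v,g)\to\tau^{1+b}\lambda^{1-q}.
\end{equation}
Then $\eff/\rho$ does not tend to $0$.
\end{lemma}
\begin{proof}
Let $p=\Pr[|P\cap S|\ge g]$. For fixed $\tau,\lambda\in(0,1]$, eventually every $\tau v$-sparse set $Z$ satisfies
\begin{equation}\label{eq:opt}
\Pr[|P\cap Z|\ge\lambda g]\le2\lambda^{-q}\tau^b\,p\,\mu(Z)/\mu(S).
\end{equation}
Indeed, if the left side is positive, then $\tau v\ge\lambda g$, because $\mu\ge1$. Then $(Z,\tau v,\lambda g)$ is a triple, its score is at most $\rho$, and~\eqref{eq:local} applies.

We first pass to a set of weight at most $v$. Let $\tau_0>0$ be a constant with $2\cdot3^q(\tau_0^b+\tau_0)\le1/2$, and put $X=\{x\in S:\mu(S\cap\Des(x))<\tau_0^2v\}$. Counting reachable pairs in two ways gives
\[
\sum_{y\in X}\mu(y)\,\mu(X\cap\Anc(y))\le\tau_0^2v\,\mu(S).
\]
So $X$ is the union of a $\tau_0v$-sparse set and a $v$-sparse set of weight at most $\tau_0\mu(S)$. By~\eqref{eq:opt}, the probability that either of them contains at least $g/3$ vertices of $P$ is at most $p/2$. Hence, with probability at least $p/2$, the chain $P$ has at least $g/3$ vertices in $S\setminus X$. The last of them has descendants in $S$ of total weight at least $\tau_0^2v$. By averaging, there is $w\in S$ such that $V^*=S\cap\Anc(w)$ satisfies
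\begin{equation}\label{eq:pstar}
p^*:=\Pr[|P\cap V^*|\ge g/3]\ge\frac{\tau_0^2\,p\,v}{2\mu(S)}=\frac{\tau_0^2\rho\,F(v,g)}{2g}.
\end{equation}

Define a system on $TC(G)$ restricted to $V^*$, with weights $\nu=\mu/v$. Since $S$ is $v$-sparse, $\nu(V^*)\le1$. Let $t=\lfloor g/9\rfloor$, so eventually $t\ge g/10$. Condition on $|P\cap V^*|\ge g/3$, split the first $3t$ vertices of $P\cap V^*$ into three consecutive blocks of size $t$, and let the middle block $P^*$ be the chain of the system. If $Z\subseteq V^*$ is $\tau$-sparse with respect to $\nu$, then~\eqref{eq:opt} and~\eqref{eq:pstar} give
\[
\Pr[P^*(Z)\ge\lambda]\le\Pr[|P\cap Z|\ge\lambda g/10]/p^*\le4\cdot10^q\tau_0^{-2}\cdot\lambda^{-q}\tau^b\nu(Z).
\]
So these systems form a $(b,d)$-stable sequence, which cannot be thin. Hence there is $\xi>0$ such that infinitely many of them have a vertex $z$ with $\Pr[z\in I(P^*)]\ge\xi$.

Put each vertex of $V^*$ in $Y$ independently with probability $1/t$. Then $\Ex|Y|\le v/t$. The set $Y$ meets both the first and the third block with probability at least $(1-1/e)^2>1/3$. If it does and $z\in I(P^*)$, then $(z,Y)$ saves at least $t-1$ on $P$. Therefore, infinitely often,
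\[
\eff\ge\frac{p^*\xi(t-1)/3}{v/t}=\Omega\big(\rho\,F(v,g)\,g/v\big)=\Omega(\rho).\qedhere
\]
\end{proof}

\section{Tubes and the Size--Diameter Tradeoff}\label{sec:tubes}
Fix a $(b,d)$-stable sequence of systems, and put $\kappa=1/(1-b)$. A \emph{scale} is a number in $\{1,\frac12,\frac14,\dots\}$.

\medskip\noindent\textbf{Convention.} In Lemmas~\ref{lem:cones}--\ref{lem:late}, each assertion holds \emph{eventually}, for every fixed choice of the scales. Constants may depend on $K,b,d$ and on the error parameters, but \emph{never on the scales}. For fixed scales, each proof uses~\eqref{eq:stable} for only finitely many pairs $(\lambda,v)$.

\subsection{Cones}
Consider a partition of $V$, and let $Q(x)$ be the part that contains $x$. The \emph{cone} of $x$ is $C(x)=Q(x)\cap\Anc(x)$. The \emph{cone distribution} $\pi_x$ picks a vertex of $C(x)$ with probability proportional to $\nu$. We study the following experiment: draw $P$, then $x\sim P$, and then $u\sim\pi_x$. Write $s=P(Q(x))$.

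For every $h>0$ and every set $Z(P)$ determined by $P$,
\begin{equation}\label{eq:density}
\Pr[u\in Z(P)\text{ and }\nu(C(x))\ge hs]\le\Ex\,\nu(Z(P))/h.
\end{equation}
Indeed, fix $P$ and a vertex $z$. We have $x\in Q(z)$ with probability $P(Q(z))$, and each such $x$ with $\nu(C(x))\ge hs$ picks $z$ with probability at most $\nu(z)/(hP(Q(z)))$.

\begin{lemma}\label{lem:cones}
For every $\eta\in(0,1)$ there are $c,C>0$ such that the following hold for every scale $r$ and every partition into at most $1/r$ parts.
\begin{enumerate}
\item[(a)] With probability at least $1-\eta$, we have $s\ge cr$ and $\nu(C(x))/s\ge c(sr)^{d/2}$.
\item[(b)] For every set $Z(P)$ determined by $P$, $\ \Pr[u\in Z(P)]\le\eta+Cr^{-d}\,\Ex\,\nu(Z(P))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma=\eta/3$. As there are at most $1/r$ parts, $\Pr[s<\gamma r]\le\gamma$. Let $\lambda\le1$ range over $\gamma r,2\gamma r,4\gamma r,\dots$, and put
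\[
v_\lambda=c_1\lambda(\lambda r)^{d/2},\qquad S_\lambda=\{x:\nu(C(x))\le v_\lambda\},
\]
where $c_1$ is a constant chosen below. For each part $Q$, the set $S_\lambda\cap Q$ is $v_\lambda$-sparse.

Call the outcome \emph{bad} if $\lambda\le s<2\lambda$ and $x\in S_\lambda$ for some $\lambda$. Given $P$, each part $Q$ has at most one $\lambda$ with $\lambda\le P(Q)<2\lambda$. The parts for which this $\lambda$ satisfies $P(S_\lambda\cap Q)<\gamma\lambda$ contribute at most $\gamma$ to the probability of a bad outcome. By~\eqref{eq:stable} and the identity $q=1+b+bd$, the other parts contribute at most
\[
\sum_\lambda\sum_Q2\lambda\Pr[P(S_\lambda\cap Q)\ge\gamma\lambda]\le2K\gamma^{-q}c_1^b\sum_\lambda(r/\lambda)^{bd/2}.
\]
The last sum is geometric and bounded independently of $r$. So this is at most $\gamma$ for a small $c_1$. If $s\ge\gamma r$ and the outcome is not bad, then $\nu(C(x))>c_1(s/2)(sr/2)^{d/2}$. This proves (a). Part (b) follows from (a) and~\eqref{eq:density} with $h=c^{1+d/2}r^d$.
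\end{proof}

\subsection{Slabs and Boundaries}
Define the \emph{height} of a vertex by
\[
\varphi(x)=\tfrac12\big(1+\nu(\Anc(x))-\nu(\Des(x))\big)\in(0,1).
\]
If $x\leadsto y$ then $\varphi(x)\le\varphi(y)$. For a scale $r$, the \emph{$r$-slabs} are the sets $\{x:(j-1)r<\varphi(x)\le jr\}$, for $j=1,\dots,1/r$. They are convex and ordered by height, and smaller scales give finer partitions. Let $\pi^r_x$ be the cone distribution for the partition into $r$-slabs. Every $u$ in the support of $\pi_y^r$ satisfies
\begin{equation}\label{eq:close}
\nu(\Anc(y)\setminus\Anc(u))+\nu(\Des(u)\setminus\Des(y))=2(\varphi(y)-\varphi(u))\le2r.
\end{equation}

Given a scale $r$ and a parameter $\gamma\in(0,1)$, define the inner boundary of $\Des(z)$ and the outer boundary of $\Anc(z)$ by
\[
\In_z=\{y\in\Des(z):\pi^r_y(\Des(z))\le1-\gamma\},\qquad
\Out_z=\{y\notin\Anc(z):\pi^r_y(\Anc(z))\ge\gamma\}.
\]
Fix $y$ and draw $u\sim\pi_y^r$. If $y\in\In_z$, then $z\in\Anc(y)\setminus\Anc(u)$ with probability at least $\gamma$. If $y\in\Out_z$, then $z\in\Des(u)\setminus\Des(y)$ with probability at least $\gamma$. So~\eqref{eq:close} implies
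\begin{equation}\label{eq:boundary}
\sum_z\nu(z)\nu(\In_z)\le2r/\gamma,\qquad\sum_z\nu(z)\nu(\Out_z)\le2r/\gamma.
\end{equation}
Next we show that a chain rarely runs along a boundary. Let
\[
J_\lambda(P)=\{z:P(\In_z)\ge\lambda\},\qquad W_\lambda(P)=\{z:P(\Out_z)\ge\lambda\}.
\]

\begin{lemma}\label{lem:tangent}
For all $\gamma,\lambda,\eta\in(0,1)$ there is $C$ such that for every scale $r$,
\[
\Pr[\nu(J_\lambda(P))>Cr^\kappa]\le\eta\qquad\text{and}\qquad\Pr[\nu(W_\lambda(P))>Cr^\kappa]\le\eta.
\]
\end{lemma}
\begin{proof}
Let $A$ be a large constant. For $j\ge1$ put
\[
\lambda_j=\frac{\lambda(j+1)}{2j},\qquad\Delta_j=\lambda_j-\lambda_{j+1}=\frac{\lambda}{2j(j+1)},\qquad v_j=2^jAr^\kappa.
\]
Let $\mathcal E_j$ be the event that $\nu(J_{\lambda_j}(P))>v_j$ and $\nu(J_{\lambda_{j+1}}(P))\le v_{j+1}$. If $\nu(J_\lambda(P))>v_1$, then $\mathcal E_j$ occurs for one of the finitely many $j$ with $v_j<1$.

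Fix such a $j$. The set $S_z=\{y\in\In_z:\nu([z,y])\le v_{j+1}\}$ is $v_{j+1}$-sparse and does not depend on $P$. Suppose that $\mathcal E_j$ occurs and $z\in J_{\lambda_j}(P)$. By Fact~\ref{fact:suffix}, the vertices $y\in P\cap\In_z$ with $P(\In_z\cap\Des(y))\ge\lambda_{j+1}$ have mass at least $\Delta_j$. Take such a $y$ and any $w\in[z,y]$. Since $\Des(y)\subseteq\Des(w)\subseteq\Des(z)$, we have $\In_z\cap\Des(y)\subseteq\In_w$. Thus $[z,y]\subseteq J_{\lambda_{j+1}}(P)$, and so $y\in S_z$. We conclude that $P(S_z)\ge\Delta_j$. By~\eqref{eq:stable} and~\eqref{eq:boundary},
\[
v_j\Pr[\mathcal E_j]\le\sum_z\nu(z)\Pr[P(S_z)\ge\Delta_j]\le K\Delta_j^{-q}v_{j+1}^b\cdot2r/\gamma.
\]
As $1+\kappa b=\kappa$, the powers of $r$ cancel, and $\Pr[\mathcal E_j]=O(j^{2q}(2^jA)^{b-1})$. For large $A$ these bounds sum to at most $\eta$. This proves the first inequality.

For the second one, choose a constant $A'$ so that with $v=A'r^\kappa$, the event $\mathcal E=\{\nu(J_{\lambda/2}(P))\le v\}$ has probability at least $1-\eta/2$. The set $S'_z=\{y\in\Out_z:\nu(\Out_z\cap\Anc(y))\le v\}$ is $v$-sparse. Suppose that $\mathcal E$ occurs and $z\in W_\lambda(P)$. The vertices $y\in P\cap\Out_z$ with $P(\Out_z\cap\Des(y))\ge\lambda/2$ have mass at least $\lambda/2$. Take such a $y$ and any $w\in\Out_z\cap\Anc(y)$. Since $w$ does not reach $z$, the sets $\Des(w)$ and $\Anc(z)$ are disjoint. Hence $\Out_z\cap\Des(y)\subseteq\In_w$, and $w\in J_{\lambda/2}(P)$. It follows that $y\in S'_z$, and so $P(S'_z)\ge\lambda/2$. Therefore
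\[
\Ex[\nu(W_\lambda(P))\mathbf 1_{\mathcal E}]\le\sum_z\nu(z)\Pr[P(S'_z)\ge\lambda/2]\le K(\lambda/2)^{-q}v^b\cdot2r/\gamma=O(r^\kappa).
\]
Markov's inequality completes the proof.
\end{proof}

\subsection{Tubes}

\begin{lemma}\label{lem:tube}
Suppose that the sequence is thin and $d\le\kappa$. For every $\eta\in(0,1)$ there is $C$ such that for every scale $r$, one can assign to each chain $P$ a convex set $T(P)$, its \emph{tube}, so that $\nu(T(P))\le Cr^\kappa$ and
\[
\Pr[x\in T(P)\text{ and }u\in T(P)]\ge1-\eta,\qquad\text{where }x\sim P,\ u\sim\pi_x^r.
\]
\end{lemma}
\begin{proof}
Let $\alpha=\eta/3$ and $\gamma=\alpha^2/28$. Let $R=Mr$, where the constant $M$ is a large power of $2$. If $R>1$, take $T(P)=V$, which is allowed for $C\ge M^\kappa$. Otherwise draw $y\sim P$ and $w\sim\pi_y^R$, independently of $(x,u)$ given $P$. We claim that
\begin{equation}\label{eq:noreach}
\Pr[u\leadsto w]\le7\gamma.
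\end{equation}
Define outer boundaries with scale $r$ and parameter $\gamma$, and consider three cases.

First, if $x\leadsto w$ then $w\in[x,y]\subseteq I(P)$. By thinness and Lemma~\ref{lem:cones}(b) at scale $R$, this eventually has probability at most $2\gamma$.

Second, consider the event $x\in\Out_w$. By Lemma~\ref{lem:tangent}, $\nu(W_\gamma(P))\le C'r^\kappa$ except with probability $\gamma$, for a constant $C'$. Let $Z(P)=W_\gamma(P)$ when this bound holds, and $Z(P)=\emptyset$ otherwise. Lemma~\ref{lem:cones}(b) at scale $R$ gives
\[
\Pr[w\in W_\gamma(P)]\le2\gamma+O(r^\kappa/R^d)\le2\gamma+O(M^{-d}).
\]
We choose $M$ so that this is at most $3\gamma$. As $x$ and $w$ are independent given $P$, we get $\Pr[x\in\Out_w]\le4\gamma$.

Third, given any $x$ and $w$ with $x\notin\Anc(w)\cup\Out_w$, we have $u\leadsto w$ with probability less than $\gamma$. This proves~\eqref{eq:noreach}.

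Let $h_P(z)=\Pr[z\leadsto w\mid P]=\Ex_{y\sim P}\,\pi^R_y(\Des(z))$, and define
\[
T'(P)=\{z:P(\Des(z))\ge\alpha\text{ and }h_P(z)\le\alpha/4\}.
\]
The first condition passes to ancestors and the second passes to descendants, so $T'(P)$ is convex. For the same reason, it contains both $u$ and $x$ if $P(\Des(x))\ge\alpha$ and $h_P(u)\le\alpha/4$. Each of these two conditions fails with probability at most $\alpha$, by Fact~\ref{fact:suffix} and~\eqref{eq:noreach}, respectively.

If $z\in T'(P)$, then the vertices $y\in P$ with $\pi_y^R(\Des(z))>1/2$ have mass at most $\alpha/2$. Hence $T'(P)\subseteq J_{\alpha/2}(P)$, where inner boundaries are now defined with scale $R$ and parameter $1/2$. By Lemma~\ref{lem:tangent}, $\nu(T'(P))\le C''R^\kappa=C''M^\kappa r^\kappa$ except with probability $\alpha$. Let $T(P)=T'(P)$ if this bound holds, and $T(P)=\emptyset$ otherwise.
\end{proof}

\begin{cor}\label{cor:sub}
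If $0<d<1/(1-b)$, then $(b,d)$ is admissible.
\end{cor}
\begin{proof}
For a thin stable sequence, Lemmas~\ref{lem:tube} and~\ref{lem:cones}(b) with $\eta=1/3$ give $2/3\le\Pr[u\in T(P)]\le1/3+O(r^{\kappa-d})$. This fails for a sufficiently small scale $r$.
\end{proof}

\subsection{The Tradeoff}\label{sec:tradeoff}

\begin{theorem}\label{thm:tradeoff}
Fix $0<\beta<1$ and let $D=\lceil n^\beta\rceil$. Every $n$-vertex digraph has a $D$-shortcut with at most $n^{\sigma(\beta)+o(1)}$ edges, where $\sigma$ is given by~\eqref{eq:sigma}. It can be computed in deterministic polynomial time.
\end{theorem}
\begin{proof}
Fix $0<\epsilon\le\min\{\beta,1/4\}$. In the setting of Section~\ref{sec:reduction}, take $g_0=n^\epsilon$ and
\[
F(v,g)=\max_{k\ge2}F_k(v,g),\qquad F_k(v,g)=g^\epsilon\,(v/g)^{2-1/k}g^{2-k}.
\]
The maximum is attained at $k(v,g)=2$ if $v\le g^5$, and at $k(v,g)=\sqrt{\ln(v/g)/\ln g}$ otherwise. We claim that for all large $n$, every $(n,D)$-instance satisfies
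\begin{equation}\label{eq:claim}
\eff\ge\rho\,n^{-3\sqrt\epsilon}/8.
\end{equation}
Let $(S,v,g)$ be an optimal triple and $p=\Pr[|P\cap S|\ge g]$.

Suppose first that $g\le n^{2\epsilon}$. There are at most $\mu(S)v$ pairs $(x,y)\in S^2$ with $x\leadsto y$. With probability at least $p$, the star $(x,\{x,y\})$ of one of these pairs saves at least $g-3\ge g/2$ on $P$. Hence
\[
\eff\ge\frac{pg}{4\mu(S)v}=\frac{\rho\,F(v,g)}{4v^2}.
\]
Taking $k=\epsilon^{-1/2}$ gives $F(v,g)/v^2\ge(2n)^{-1/k}g^{-k}\ge n^{-3\sqrt\epsilon}/2$, so~\eqref{eq:claim} holds.

Thus, if the claim fails, there is a sequence of instances with $n\to\infty$, $g>n^{2\epsilon}$ and $\eff/\rho\to0$. Along it $g/g_0\to\infty$, and eventually $2\le k(v,g)\le\epsilon^{-1/2}$. Pass to a subsequence on which $k(v,g)$ converges to some $k_*$. For fixed $\tau$ and $\lambda$, we also have $k(\tau v,\lambda g)\to k_*$, because $g\to\infty$. Now
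\[
F_k(\tau v,\lambda g)/F_k(v,g)=\tau^{2-1/k}\lambda^{\epsilon-k+1/k},
\]
and $F(\tau v,\lambda g)/F(v,g)$ lies between the values of this expression at $k=k(v,g)$ and at $k=k(\tau v,\lambda g)$. So~\eqref{eq:local} holds with $b=1-1/k_*$ and $d=k_*-\epsilon/b$. Since $0<d<k_*=1/(1-b)$, this pair is admissible by Corollary~\ref{cor:sub}. This contradicts Lemma~\ref{lem:extremal} and proves the claim.

By~\eqref{eq:rho} and~\eqref{eq:claim}, Lemma~\ref{lem:greedy} applies with $f=8n^{3\sqrt\epsilon}F(2n,D)=O(n^{\sigma(\beta)+\epsilon+3\sqrt\epsilon})$. The algorithm does not depend on $\epsilon$, which can be arbitrarily small.
\end{proof}

\noindent\textbf{The Known Lower Bound.} For comparison we recall the lattice construction used in~\cite{Hes03,HP21}, here with Behrend's spheres~\cite{Beh46} as directions. Let $\beta\le1/10$, $t=\lceil\sqrt{2/\beta}\rceil$, $\ell=D+1$ and $R=\lfloor(n/(\ell+1))^{1/t}/(2\ell)\rfloor$. Note that $R\to\infty$, since $\beta(t+1)<1$. Take a set $X\subseteq\{1,\dots,R\}^t$ of at least $R^{t-2}/t$ vectors of equal Euclidean norm. Form $\ell+1$ layers, each a copy of $\{1,\dots,2\ell R\}^t$, and for every $a\in X$ connect $x$ to $x+a$ in the next layer, if it exists.

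For $x\in\{1,\dots,\ell R\}^t$ and $a\in X$, the path $x,x+a,\dots,x+\ell a$ is the only path between its endpoints, by strict convexity. Two such paths share at most one vertex, so each needs its own shortcut edge. Their number is at least $(\ell R)^tR^{t-2}/t=\Omega(n^{2-2/t}/\ell^t)=\Omega(n^{2-2\sqrt{2\beta}-\beta})$.

\section{Shortcuts of Linear Size}
The main task of this section is to prove that the borderline pair $(b,d)=(1/2,2)$ is admissible. Until Corollary~\ref{cor:critical}, we assume that a thin $(1/2,2)$-stable sequence is given. Thus $q=5/2$ and $\kappa=d=2$.

\subsection{Upper Bounds on Cones}

\begin{lemma}\label{lem:upper}
For every $\eta\in(0,1)$ there is $A\ge1$ such that for every scale $r$, with probability at least $1-\eta$ over $P$ and $x\sim P$, the $r$-slab $B$ of $x$ satisfies
\[
P(B)\le Ar\qquad\text{and}\qquad\nu(B\cap\Anc(x))\le Ar^3.
\]
\end{lemma}
\begin{proof}
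Here $s=P(B)$ and $C(x)=B\cap\Anc(x)$. Apply~\eqref{eq:density} to the tubes of Lemma~\ref{lem:tube} with error $\eta/3$. For a large constant $A_1$, it gives $\nu(C(x))/s<A_1r^2$ except with probability $2\eta/3$. By Lemma~\ref{lem:cones}(a), $\nu(C(x))/s\ge csr$ except with probability $\eta/3$. Together these imply $s\le A_1r/c$ and $\nu(C(x))\le A_1^2r^3/c$.
\end{proof}

\subsection{Late Vertices}
Fix $\eta=1/100$. Let $C_0$ and $A$ be the corresponding constants of Lemmas~\ref{lem:tube} and~\ref{lem:upper}, and fix a power of two $\theta\le\eta/(4A)$. From now on these four numbers are constants. For a scale $r$, let $T(P)$ be the tubes of Lemma~\ref{lem:tube}, so that $\nu(T(P))\le C_0r^2$.

\begin{definition}
For a scale $L$, the set $\Late_L(P)$ consists of all $w\in T(P)$ with the following property: $w$ reaches some vertex of $P$, and the first such vertex lies in the same $L$-slab as $w$, but in a different $\theta L$-slab.
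\end{definition}

\begin{lemma}\label{lem:late}
There are constants $M,\epsilon>0$ such that for all scales $r$ and $L$ with $Mr\le L$,
\[
\Ex\,\nu(\Late_L(P))\ge\epsilon\,C_0r^2.
\]
\end{lemma}
\begin{proof}
Suppose that the inequality fails. We choose $M$ in Step~1 and $\epsilon$ in Step~4, and no other constant depends on $\epsilon$. Let $B(y)$ denote the $L$-slab of $y$, and call the $\theta L$-slabs \emph{subslabs}. Put
\[
v=AC_0r^2L/\eta.
\]

\smallskip\noindent\textbf{Step 1: A family of small sparse sets.}
Let $\psi(y)=\nu(B(y)\cap\Anc(y))$ and $R=Mr$, where $M$ is a power of $2$. Partition $V$ as follows. The vertices with $\psi(y)>AL^3$ form one part. The others are grouped according to $B(y)$ and $\lceil\psi(y)/(ARL^2)\rceil$. There are at most $1+(1/L)(L/R)\le2/R$ parts. Let $\pi'_y$ be the cone distribution of this partition. By Lemma~\ref{lem:cones}(b), for $x\sim P$,
\begin{equation}\label{eq:escape}
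\Ex\,\pi'_x(T(P))\le\eta+O(r^2/R^2)\le2\eta,
\end{equation}
where we fix $M$ large enough for the last inequality. For $z\in V$ define the $v$-sparse set
\[
S_z=\big\{y\in B(z)\cap\Des(z):\ \psi(y)\le AL^3,\ \ \pi'_y(\Des(z))\le\tfrac12,\ \ \nu([z,y])\le v\big\}.
\]
Fix $y$ with $\psi(y)\le AL^3$ and draw $u'\sim\pi'_y$. The set $B(y)\cap(\Anc(y)\setminus\Anc(u'))$ has weight $\psi(y)-\psi(u')\le ARL^2$. It contains each $z$ with $y\in S_z$ with probability at least $1/2$. Therefore
\begin{equation}\label{eq:total}
\sum_z\nu(z)\nu(S_z)\le2AMrL^2.
\end{equation}

\smallskip\noindent\textbf{Step 2: One of these sets carries many chains.}
Call a pair $(z,P)$ \emph{good} if the following hold.
\begin{itemize}
\item $z\in T(P)$.
\item Both $\Late_L(P)\cap B(z)$ and $I(P)$ have weight at most $\epsilon v$.
\item There are three distinct subslabs $B_1,B_2,B_3$ of $B(z)$, in increasing order of height, with $P(S_z\cap T(P)\cap B_j)\ge\eta\theta L/2$ for $j=1,2,3$.
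\end{itemize}
Draw $P$, $x\sim P$ and $u\sim\pi^r_x$, and let $B=B(x)=B(u)$. We show that $(u,P)$ is good with probability at least $1-11\eta$. Call a vertex $y\in P$ \emph{regular} if $y\in T(P)$, $\psi(y)\le AL^3$, $\pi'_y(T(P))\le1/2$, and the subslab of $y$ has mass at most $A\theta L$. Consider the following events.
\begin{enumerate}
\item[(i)] $u\in T(P)$, the vertex $x$ is regular, and $P(B)\le AL$.
\item[(ii)] The regular vertices in $B\cap\Des(x)$ have mass at least $\eta L$.
\item[(iii)] $\nu(T(P)\cap B)\le v$, $\ \nu(\Late_L(P)\cap B)\le\epsilon v$, and $\nu(I(P))\le\epsilon v$.
\end{enumerate}
Event (i) fails with probability at most $\eta+2\eta+4\eta$, by Lemma~\ref{lem:tube}, Lemma~\ref{lem:upper} at scales $L$ and $\theta L$, and~\eqref{eq:escape}. By Fact~\ref{fact:suffix}, applied to the regular vertices of each of the $1/L$ slabs, (i) holds and (ii) fails with probability at most $\eta$. Next, every set $Z(P)$ determined by $P$ satisfies
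\[
\Ex[\nu(Z(P)\cap B)\,\mathbf 1_{P(B)\le AL}]\le AL\cdot\Ex\,\nu(Z(P)).
\]
The right side is at most $\eta v$ for $Z=T$, and at most $\eta\epsilon v$ for $Z=\Late_L$, by our assumption. So by Markov's inequality and thinness, (i) holds and (iii) fails with probability at most $3\eta$.

Suppose that (i)--(iii) hold, and let $y\in B\cap\Des(x)$ be regular. By convexity, $[u,y]\subseteq T(P)\cap B$. Hence $\nu([u,y])\le v$ and $\pi'_y(\Des(u))=\pi'_y([u,y])\le1/2$. So $y\in S_u\cap T(P)$. These vertices $y$ have total mass at least $\eta L$, and each of the $1/\theta$ subslabs of $B$ contributes at most $A\theta L\le\eta L/4$. Thus the third largest contribution is at least $\eta\theta L/2$, and $(u,P)$ is good.

Lemma~\ref{lem:cones}(b), applied to $Z(P)=\{z:(z,P)\text{ is good}\}$, now gives
\[
\sum_z\nu(z)\Pr[(z,P)\text{ is good}]=\Omega(r^2).
\]
Compare this with~\eqref{eq:total}, and note that each $z$ has at most $\theta^{-3}$ triples of subslabs. We can therefore fix $z,B_1,B_2,B_3$ such that the event $\mathcal F$ that $(z,P)$ is good with these subslabs has positive probability, and
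\[
\Pr[\mathcal F]=\Omega\big(rL^{-2}\nu(S)\big),\qquad\text{where }S=S_z.
\]
For $P\in\mathcal F$, let $P_j$ be the subchain $P\cap S\cap T(P)\cap B_j$. If $P_j(Z)\ge\lambda$, then $P(Z)\ge\lambda\eta\theta L/2$. Also, $L^{-5/2}v^{1/2}=O(rL^{-2})$. So by~\eqref{eq:stable} there is a constant $C_1\ge1$ such that for fixed $\lambda,\tau\in(0,1]$, every $\tau v$-sparse set $Z\subseteq S$ satisfies
\begin{equation}\label{eq:inherit}
\Pr[P_j(Z)\ge\lambda\mid\mathcal F]\le C_1\lambda^{-5/2}\tau^{1/2}\,\nu(Z)/\nu(S),\qquad j=1,2,3.
\end{equation}

\smallskip\noindent\textbf{Step 3: Many chains have almost the same ancestors.}
For $y\in S\cap B_3$, let $N(y)=S\cap\Anc(y)\cap(B_1\cup B_2)$. We use the following observation.
\begin{quote}
$(*)$ If $P\in\mathcal F$, $y\in P_3$ and $w\in N(y)\setminus\Late_L(P)$, then $w$ reaches every vertex of $P$ that lies in a higher subslab than $w$.
\end{quote}
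Indeed, $w\in[z,y]\subseteq T(P)$. The first vertex of $P$ reachable from $w$ lies in $[w,y]\subseteq B(z)$. As $w\notin\Late_L(P)$, this vertex lies in the subslab of $w$, so it precedes all vertices of $P$ in higher subslabs.

Partition $S\cap B_3$ into \emph{slices} according to $\lfloor\nu(N(y))/(\epsilon v)\rfloor$. For $y,y'\in P_3$, observation $(*)$ gives $N(y)\setminus N(y')\subseteq\Late_L(P)\cap B(z)$. So $\nu(N(y))$ varies by at most $\epsilon v$ on $P_3$, and $P_3$ meets at most two slices. Let
\[
U=\big\{y\in S\cap B_3:\ \Ex[P_3(\{y\})\mid\mathcal F]\ge\nu(y)/(4\nu(S))\big\},
\]
and let $U_0,U_1,\dots$ be the intersections of $U$ with the slices. We have $\Ex[1-P_3(U)\mid\mathcal F]\le1/4$. Hence, given $\mathcal F$, with probability at least $1/2$ we have $P_3(U)\ge1/2$, and then $P_3(U_i)\ge1/4$ for some $i$.

Fix $\tau=(100C_1)^{-2}$. If every $U_i$ were $\tau v$-sparse, then summing~\eqref{eq:inherit} over $i$ would give $1/2\le32C_1\tau^{1/2}$, which is false. So there are $i$ and $y_0\in U_i$ such that $X=U_i\cap\Anc(y_0)$ has weight more than $\tau v$. Let $\mathcal G\subseteq\mathcal F$ be the event that $P_3$ meets $X$. By the definition of $U$,
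\begin{equation}\label{eq:G}
\Pr[\mathcal G\mid\mathcal F]\ge\Ex[P_3(X)\mid\mathcal F]\ge\tau v/(4\nu(S)).
\end{equation}
For $P\in\mathcal G$, pick $y_P\in P_3\cap X$. This vertex reaches $y_0$ and lies in the same slice. Therefore
\[
P_1\cup P_2\subseteq N(y_P)\subseteq N(y_0),\qquad\nu(N(y_0)\setminus N(y_P))\le\epsilon v.
\]

\smallskip\noindent\textbf{Step 4: Two such chains contradict thinness.}
For $P\in\mathcal G$ define the exceptional set
\[
Z(P)=\big(N(y_0)\setminus N(y_P)\big)\cup\big(S\cap\Late_L(P)\big)\cup\big(S\cap I(P)\big).
\]
It has weight at most $3\epsilon v$. Any fixed set $Z\subseteq S$ is $v$-sparse. If $\nu(Z)\le3\epsilon v$, then~\eqref{eq:inherit} and~\eqref{eq:G} give, for $j=1,2$,
\[
\Ex[P_j(Z)\mid\mathcal G]\le\tfrac18+\Pr[P_j(Z)\ge\tfrac18\mid\mathcal G]\le\tfrac18+12\cdot8^{5/2}C_1\epsilon/\tau\le\tfrac14,
\]
where we fix $\epsilon$ small enough for the last inequality.

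Draw two independent chains $P$ and $P'$ conditioned on $\mathcal G$, and then $w_1\sim P_1$ and $w_2\sim P'_2$. With probability at least $1/2$, we have $w_1\notin Z(P')$ and $w_2\notin Z(P)$. Fix such an outcome. Both $w_1$ and $w_2$ lie in $N(y_0)$. Hence $w_1\in N(y_{P'})\setminus\Late_L(P')$, and $(*)$ gives $w_1\leadsto w_2$. Also $w_2\in N(y_P)$, so $w_2\leadsto y_P$. Since $w_1$ and $y_P$ lie on $P$, we get $w_2\in S\cap I(P)\subseteq Z(P)$, a contradiction.
\end{proof}

\begin{cor}\label{cor:critical}
The pair $(1/2,2)$ is admissible.
\end{cor}
\begin{proof}
Suppose that a thin $(1/2,2)$-stable sequence exists, and let $M$ and $\epsilon$ be as in Lemma~\ref{lem:late}. Fix an integer $t>1/\epsilon$ and a scale $r$ with $Mr\le\theta^{t}$. Since the partitions into slabs are nested, the sets $\Late_L(P)$ for $L=1,\theta,\dots,\theta^{t-1}$ are pairwise disjoint subsets of $T(P)$. So eventually $C_0r^2\ge\Ex\,\nu(T(P))\ge t\epsilon\,C_0r^2$, which is impossible.
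\end{proof}

\subsection{Improving the Exponent}

\begin{lemma}\label{lem:delta}
There is a constant $0<\delta\le1/2$ such that for all large $n$ and all $n^{(1-\delta)/3}\le D\le n$, every $(n,D)$-instance has $\eff\ge D/f$, where $f=(2n/D)^{3/2-\delta}=O(n^{1-\delta/6})$ up to a universal constant factor.
\end{lemma}
\begin{proof}
Let $g_0=1$ and $F_\delta(v,g)=(v/g)^{3/2-\delta}$. We claim that for some $\delta\in(0,1/2]$, every instance with $F_\delta(2n,D)\le\delta n$ has $\eff\ge\delta D/F_\delta(2n,D)$.

Otherwise, choose a counterexample for each $\delta=\frac12,\frac13,\frac14,\dots$, and equip it with the cost function $F_\delta$. By~\eqref{eq:rho}, $\eff/\rho\to0$ along this sequence. Let $(S,v,g)$ be the optimal triples. By the definition of $\mu$,
\[
g\Pr[|P\cap S|\ge g]\le\Ex|P\cap S|\le(D/n)\mu(S).
\]
Hence $\rho\le(D/n)\,v/F_\delta(v,g)\le Dg/n$. Together with~\eqref{eq:rho}, this gives $g\ge n/F_\delta(2n,D)\ge1/\delta\to\infty$. Moreover, $F_\delta(\tau v,\lambda g)/F_\delta(v,g)\to(\tau/\lambda)^{3/2}$, which is~\eqref{eq:local} for $(b,d)=(1/2,2)$. This contradicts Lemma~\ref{lem:extremal} and Corollary~\ref{cor:critical}, and proves the claim.

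Finally, $(\frac23+\frac\delta3)(\frac32-\delta)\le1-\frac\delta6$. So for $D\ge n^{(1-\delta)/3}$ we have $F_\delta(2n,D)=O(n^{1-\delta/6})$, which is at most $\delta n$ for large $n$. The lemma follows with $f=F_\delta(2n,D)/\delta$.
\end{proof}

Lemmas~\ref{lem:greedy} and~\ref{lem:delta} give the main result.

\begin{theorem}\label{thm:linear}
There is a universal constant $\delta>0$ such that for every $n$-vertex digraph and every integer $D$ with $n^{(1-\delta)/3}\le D\le n$, a $D$-shortcut with $O((n/D)^{3/2-\delta}\log n)$ edges exists and can be computed in deterministic polynomial time. In particular, $O(n^{1-\delta/6}\log n)=o(n)$ edges suffice to reduce the diameter to $\lceil n^{1/3-\delta_0}\rceil$, where $\delta_0=\delta/3$.
\end{theorem}

\section{Exact Hopsets for Unweighted Graphs}
We apply Lemma~\ref{lem:delta} to the standard time-expanded graph. Although this graph is larger, projecting a star back to $G$ multiplies its efficiency by a comparable factor.

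\begin{theorem}\label{thm:hopset}
Every $n$-vertex unweighted graph, directed or undirected, has an exact hopset with $O(n)$ edges and hopbound $O(n^{1/2-\delta_0})$. It can be computed in deterministic polynomial time.
\end{theorem}
\begin{proof}
Treat an undirected edge as two opposite arcs, and assume that $n$ is large. Let $\Lambda=\lceil3\sqrt n\ln n\rceil$, $N=2\Lambda n$ and $D=\lceil N^{(1-\delta)/3}\rceil$. Then $D=O(n^{1/2-\delta_0})$. Let $G^\times$ be the $N$-vertex digraph on $V\times\{1,\dots,2\Lambda\}$ that has an arc from $(x,t)$ to $(y,t+1)$ for every $(x,y)\in E$ and $t<2\Lambda$.

We first handle pairs at distance at most $\Lambda$. The \emph{hop count} of a pair is the least number of edges on a shortest path in the weighted graph $G\cup H$. As in Algorithm~\ref{alg:greedy}, while some of these pairs have hop count greater than $D$, fix a path attaining the hop count for each of them, and cut it into subpaths with $D$ vertices. Choose one of the subpaths, $(x_1,\dots,x_D)$, and an offset $s\in\{1,\dots,\Lambda\}$ uniformly and independently. The vertices $(x_j,s+d_G(x_1,x_j))$ form a random chain of $G^\times$. By Lemma~\ref{lem:delta} and the procedure in Lemma~\ref{lem:greedy}, we find a star $((z,t),Y)$ of $G^\times$ of efficiency at least $D/(3f)$, where $f=O(N^{1-\delta/6})$. For every $(y,t')\in Y$, add to $H$ the edges of $TC(G)$ between $y$ and $z$, weighted by distances in $G$.

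Suppose that this star has positive saving on the lift of a subpath with offset $s$, by a detour between positions $a$ and $a'$. Then $G$ has a walk from $x_a$ through $z$ to $x_{a'}$ of length exactly $d_G(x_a,x_{a'})$. So the new edges save at least as many hops on the subpath, without changing its weight. Moreover, $t=s+d_G(x_1,z)$, so this happens for at most one offset of each subpath. The average saving per subpath is therefore at least $\Lambda|Y|D/(3f)$. The potential argument of Lemma~\ref{lem:greedy}, with hop counts in place of distances, shows that we add $O((f/\Lambda)\log n)=o(n)$ edges in total. At the end, all pairs at distance at most $\Lambda$ have hop count at most $D$.

For the other pairs we use the hitting-set idea of~\cite{UY91}. Fix a shortest path in $G$ for every pair at distance exactly $\Lambda$. Since $n^2(1-\Lambda/n)^{\sqrt n}<1$, the greedy hitting-set algorithm finds at most $\lceil\sqrt n\rceil$ \emph{hubs} that meet all these paths. Add the $O(n)$ edges between reachable pairs of hubs, weighted by their distances. A pair at distance at most $2\Lambda$ has hop count at most $2D$. For a pair at a larger finite distance, take a shortest path, and replace its first and last $\Lambda$ edges by the fixed paths. Each of the two contains a hub, so the hop count is at most $2D+1$.
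\end{proof}

\end{document}
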